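\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}

\numberwithin{equation}{section}

\begin{document}

\title[Partitions of unity and rotund norms]{Partitions of unity and
locally uniformly rotund norms on smooth Banach spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that every Banach space with a $C^\infty$ smooth bump function,
separable or not, admits $C^\infty$ smooth partitions of unity, and that a
$C^{k+1}$ smooth bump function yields $C^k$ smooth partitions of unity.
Hence continuous mappings on paracompact manifolds modelled on such spaces
can be finely approximated by smooth ones. By the same method we prove that
every Banach space with a Fr\'echet differentiable norm has an equivalent
locally uniformly rotund norm.
\end{abstract}

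\maketitle

\section{Introduction and main results}

On a separable Banach space, one smooth bump function is enough to produce
smooth partitions of unity \cite{BF}. One chooses a sequence of bumps
$\varphi_n$ with values in $[0,1]$ and small supports, so that the interiors
of the sets $\{\varphi_n=1\}$ cover the space, and puts
\begin{equation}\label{ordered}
\psi_n=\varphi_n\prod_{j<n}(1-\varphi_j).
\end{equation}
Here the pieces are put in order, and each is switched off by the preceding
ones. Azagra, Ferrera, L\'opez-Mesas and Rangel \cite{AFLR} used this formula
to glue local approximations whose errors are chosen small in comparison
with the cut-off functions. In this way they approximated Lipschitz functions
on separable Riemannian manifolds by smooth functions with almost the same
Lipschitz constant.

Without separability no such sequence exists, and it is an old problem whether
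a $C^k$ smooth bump function still yields $C^k$ smooth partitions of unity;
see \cite[Chapter VIII]{DGZ}, \cite{FM} and \cite[Chapter 7]{HJ}.
Toru\'nczyk \cite{Tor} settled the case of Hilbert spaces, and characterized
the existence of such partitions by means of embeddings into $c_0(\Gamma)$.
The answer is affirmative when the space is weakly compactly generated
\cite{GTWZ}, when its dual is \cite{McL}, and when it is a $C(K)$ space
\cite{HH}. Further criteria are due to Vanderwerff \cite{Van}, Haydon
\cite{Hay96} and Johanis \cite{Joh}. All of these results ask for some
structure besides the bump function. As far as we know, the general question
has remained open for every $k$, including $k=\infty$.

A second old problem asks whether a Banach space with a Fr\'echet
differentiable norm must have an equivalent locally uniformly rotund norm; see
\cite{Hay08, MOTV}. Molt\'o, Orihuela, Troyanski and Valdivia proved this when
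the dual norm is G\^ateaux differentiable (see \cite{MOTV}). Haydon proved it
for spaces of continuous functions on trees \cite{Hay99}, and for all spaces
whose dual norm is locally uniformly rotund \cite{Hay08}. The latter hypothesis
is strictly stronger than Fr\'echet smoothness, even up to renorming, as the
space $C[0,\omega_1]$ shows \cite[Chapter VII]{DGZ}.

In this note we solve the first problem for $k=\infty$, and the second one in
full. Our starting point is that the gluing in \eqref{ordered} still works
when each $\varphi_n$ is replaced by a locally finite family of functions. To
find these families, we let every point $x$ select polygonal paths issuing from
the origin. At a vertex $y$, the next direction is read from the derivative at
$x-y$ of a smooth substitute for the norm. These choices can be sorted into
countably many locally finite families, and a variational principle shows that
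the paths come arbitrarily close to $x$. The renorming theorem uses paths of the
same kind, and glues convex functions by ordering the pieces and giving them
small weights.

All spaces are real, manifolds are Hausdorff, and smoothness is meant in the
Fr\'echet sense. A {\em bump function} is a real function with bounded nonempty
support. A partition of unity is {\em subordinated} to an open covering if the
supports of its members form a locally finite family which refines the
covering. We agree that $\infty+1=\infty$.

\begin{thm}\label{partitions}
Let $1\leq k\leq\infty$, and let $X$ be a Banach space with a $C^{k+1}$ smooth
bump function. Let $M$ be a paracompact $C^k$ manifold modelled on $X$, for
instance an open subset of $X$. Then every open covering of $M$ has a
subordinated $C^k$ smooth partition of unity.
\end{thm}

For finite $k$ the theorem loses one derivative. We have not been able to avoid
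this, so we leave open whether, for finite $k$, a $C^k$ smooth bump function
suffices. In the special classes treated in \cite{GTWZ, McL, HH} there is no
loss.

\begin{defn}
A norm $|\cdot|$ is {\em locally uniformly rotund} if the conditions
$|x|=|x_l|=1$ and $|x+x_l|\to 2$ imply that $|x_l-x|\to 0$.
\end{defn}

\begin{thm}\label{LUR}
Let $X$ be a Banach space whose norm is Fr\'echet differentiable away from the
origin. Then $X$ has an equivalent locally uniformly rotund norm.
\end{thm}

The smooth norm cannot be replaced here by a smooth bump function, since some of
the spaces in \cite{Hay99} have $C^\infty$ smooth bump functions and no
equivalent strictly convex norm.

Before turning to the proofs, which occupy Sections 2 and 3, we record two
consequences.

\begin{cor}
For a Banach space $X$ the following statements are equivalent.
\begin{enumerate}
\item $X$ has a $C^\infty$ smooth bump function.
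\item Every open covering of a paracompact $C^\infty$ manifold $M$ modelled on
$X$ has a subordinated $C^\infty$ smooth partition of unity.
\item For every such $M$, every Banach space $Y$, and all continuous mappings
$f:M\to Y$ and $\varepsilon:M\to(0,+\infty)$, there is a $C^\infty$ smooth
$g:M\to Y$ with $\|f(p)-g(p)\|\leq\varepsilon(p)$ for all $p\in M$.
\end{enumerate}
\end{cor}
\begin{proof}
Theorem \ref{partitions} shows that (1) implies (2). Assume (2), and consider the
open sets $U_p=\{q:\|f(q)-f(p)\|<\varepsilon(q)\}$. If $(\psi_i)$ is a smooth
partition of unity with $\operatorname{supp}\psi_i\subset U_{p_i}$, then
$g=\sum_i\psi_i f(p_i)$ satisfies (3). Finally, (3) provides a smooth
$g:X\to\mathbb{R}$ within $1/4$ of the norm. Composing $g$ with a smooth function
which is $1$ on $(-\infty,1/4]$ and $0$ on $[1/2,+\infty)$ gives a bump function.
\end{proof}

\begin{cor}
A Banach space with a Fr\'echet differentiable norm has an equivalent strictly
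convex norm on whose unit sphere the weak and norm topologies agree.
\end{cor}
\begin{proof}
Every locally uniformly rotund norm has these two properties
\cite[Chapter II]{DGZ}.
\end{proof}

\section{Proof of Theorem \ref{partitions}}

We first replace the bump by a homogeneous function $\nu$, and prove a lemma on
polygonal paths which will also be used in Section 3. Next we use linear
functionals on $X^*$ to choose directions of descent for $\nu$ in a smooth and
locally finite way. Repeating this choice along paths, we obtain a base for the
topology of $X$, whose members are then glued as in \eqref{ordered}. We write
$B_X$ for the closed unit ball of $X$.

The main external tool is the following principle \cite{Eke}.

\begin{thm}[Ekeland]\label{Ekeland}
Let $(C,d)$ be a nonempty complete metric space, let $h:C\to\mathbb{R}$ be
continuous and bounded below, and let $\varepsilon>0$. Then there is $y_0\in C$
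such that $h(y)\geq h(y_0)-\varepsilon d(y,y_0)$ for all $y\in C$.
\end{thm}

In particular, if $C$ is a Banach space and $h$ is differentiable, then
$\|h'(y_0)\|\leq\varepsilon$.

The first lemma is due to Leduc \cite{Led}. We include its short proof.

\begin{lem}\label{gauge}
If $X$ has a $C^{k+1}$ smooth bump function, then there are a number $L\geq1$ and
a continuous function $\nu:X\to[0,+\infty)$, of class $C^{k+1}$ on
$X\setminus\{0\}$, such that
$$
\|x\|\leq\nu(x)\leq L\|x\| \quad\textrm{and}\quad \|\nu'(x)\|\geq 1
\qquad\textrm{for all } x\neq0.
$$
\end{lem}
\begin{proof}
By translating and dilating the bump, and composing it with a smooth real
function, we get a $C^{k+1}$ function $\beta:X\to[0,1]$ and a number $L\geq 1$
such that $\beta(x)=1$ if $\|x\|\leq 1/L$, and $\beta(x)=0$ if $\|x\|\geq1$. Put
$\nu(0)=0$ and
$$
\nu(x)=\Big(\int_0^\infty\beta(tx)\,dt\Big)^{-1}\qquad(x\neq0).
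$$
The integral lies between $1/(L\|x\|)$ and $1/\|x\|$, which gives the bounds on
$\nu$. For $x$ near a point $x_0\neq0$ it can be taken over the fixed compact
interval $[0,2/\|x_0\|]$, so $\nu$ is of class $C^{k+1}$ there. Finally, $\nu$ is
positively homogeneous, hence $\nu'(x)(x)=\nu(x)\geq\|x\|$.
\end{proof}

\begin{lem}\label{descent}
Let $X$ be a Banach space, and let $\nu:X\to[0,+\infty)$ be continuous, and of
class $C^1$ on $X\setminus\{0\}$. Let $x\in X$ and $\emptyset\neq A\subset X$.
Suppose that for every $y\in A\setminus\{x\}$ there is $v\in B_X$ such that
$$
\nu'(x-y)(v)\geq\tfrac12, \quad\textrm{and}\quad y+qv\in A
\ \textrm{ for all } q\in\mathbb{Q}\cap(0,1).
$$
Then $x\in\overline{A}$.
\end{lem}
\begin{proof}
Assume that $x\notin\overline A$. By Theorem \ref{Ekeland} there is
$y_0\in\overline A$ such that
\begin{equation}\label{almostmin}
\nu(x-y)\geq\nu(x-y_0)-\tfrac18\|y-y_0\|\qquad\textrm{for all }y\in\overline A.
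\end{equation}
Let $z=x-y_0\neq0$. Choose a rational $r\in(0,1)$ such that $2r<\|z\|$, and
$\|\nu'(w)-\nu'(z)\|\leq1/8$ whenever $\|w-z\|\leq2r$.

Take $y\in A$ with $\|y-y_0\|\leq r$, and let $v$ be given by the hypothesis. Every
point $w$ of the segment from $x-y$ to $x-y-rv$ satisfies $\|w-z\|\leq 2r$, and so
$$
\nu'(w)(v)\geq\nu'(x-y)(v)-\tfrac14\geq\tfrac14 .
$$
Since $y+rv\in A$, this and \eqref{almostmin} give
$$
\nu(z)-\tfrac18\big(\|y-y_0\|+r\big)\leq\nu(x-y-rv)\leq\nu(x-y)-\tfrac r4 .
$$
Letting $y$ tend to $y_0$ within $A$ we obtain $r/4\leq r/8$, which is absurd.
\end{proof}

For the rest of this section $X$ is as in Theorem \ref{partitions}, and $\nu$ is
given by Lemma \ref{gauge}.

The next lemma is not new. It follows from the decomposition of duals of Asplund
spaces obtained by Fabian and Godefroy \cite{FG}, which extends work of Tacon
\cite{Tac}. Their method becomes quite short when $\nu$ is available, so we give
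the details.

\begin{lem}\label{dual}
There are a set $\Gamma$, functionals $\phi_\gamma\in B_{X^{**}}$ and separable
subspaces $E_\gamma\subset X^*$, $\gamma\in\Gamma$, such that for every $f\in X^*$:
\begin{enumerate}
\item[(i)] the set $\{\gamma:|\phi_\gamma(f)|\geq\varepsilon\}$ is finite for each
$\varepsilon>0$;
\item[(ii)] $f$ lies in the closed linear span of
$\bigcup\{E_\gamma:\phi_\gamma(f)\neq0\}$.
\end{enumerate}
\end{lem}
\begin{proof}
For a closed subspace $Y$ of $X$, let $D(Y)\subset X^*$ be the closed linear span
of $\{\nu'(y):y\in Y,\ y\neq0\}$. Since $\nu'$ is continuous, the density character
of $D(Y)$ is at most $\max\{\aleph_0,\operatorname{dens}Y\}$. For the same reason,
if $Y$ is the closure of the union of a chain of closed subspaces $Y_\alpha$, then
$D(Y)$ is the closure of the union of the $D(Y_\alpha)$.

The restrictions to $Y$ of the elements of $D(Y)$ are dense in $Y^*$. Indeed, for
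$f\in Y^*$ the function $\nu^2-f$ is bounded below and differentiable on $Y$. Its
derivative is $2\nu(y)\nu'(y)|_Y-f$ at $y\neq0$, and $-f$ at $0$. By Theorem
\ref{Ekeland} this derivative takes values of arbitrarily small norm. In particular
$D(X)=X^*$.

Call $Y$ {\em admissible} if $\|f|_Y\|=\|f\|$ for all $f\in D(Y)$. The spaces
$\{0\}$ and $X$ are admissible, and so is the closure of the union of a chain of
admissible subspaces. If $Y$ is admissible, the restriction map $D(Y)\to Y^*$ is an
isometry with dense range, hence is onto. So for each $f\in X^*$ there is a unique
$P_Yf\in D(Y)$ which agrees with $f$ on $Y$, and $P_Y$ is a linear projection of
$X^*$ onto $D(Y)$ with $\|P_Y\|\leq1$.

If $Z$ is admissible, $\tau$ is an infinite cardinal and $S\subset Z$ has density at
most $\tau$, then there is an admissible $Y$ with $S\subset Y\subset Z$ and
$\operatorname{dens}Y\leq\tau$. To see this, let $Z_1$ be the closed linear span of
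$S$. Given $Z_n\subset Z$, choose a dense subset of $D(Z_n)$ of cardinality at most
$\tau$, and for each $f$ in it a sequence in $B_Z$ along which $f$ tends to $\|f\|$.
Let $Z_{n+1}$ be the closed linear span of $Z_n$ and all these sequences. The closure
$Y$ of $\bigcup_nZ_n$ is as required.

We now prove, by induction on $\operatorname{dens}Z$, that for every admissible $Z$
there is a family $(\phi_\gamma,E_\gamma)$ for which (i) and (ii) hold for all
$f\in D(Z)$. The case $Z=X$ is the lemma.

If $Z$ is separable, take a dense sequence $(z_n)$ in $B_Z$ and put
$\phi_n(f)=f(z_n)/n$ and $E_n=D(Z)$. A nonzero $f\in D(Z)$ does not vanish on $Z$,
so (i) and (ii) hold.

Suppose that $\kappa=\operatorname{dens}Z$ is uncountable, and let
$\{z_\alpha:\alpha<\kappa\}$ be dense in $Z$. By the preceding remarks there is an
increasing chain $(Y_\alpha)_{\alpha\leq\kappa}$ of admissible subspaces of $Z$ with
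$$
Y_0=\{0\},\qquad z_\alpha\in Y_{\alpha+1},\qquad
\operatorname{dens}Y_\alpha\leq\max\{\aleph_0,|\alpha|\},
$$
and with $Y_\lambda=\overline{\bigcup_{\alpha<\lambda}Y_\alpha}$ at limit ordinals
$\lambda$. Thus $Y_\kappa=Z$. Write $P_\alpha=P_{Y_\alpha}$ and
$Q_\alpha=P_{\alpha+1}-P_\alpha$. Then $\|Q_\alpha\|\leq2$, and $Q_\alpha$ takes
values in $D(Y_{\alpha+1})$.

Fix $f\in D(Z)$, so that $P_0f=0$ and $P_\kappa f=f$. For every limit ordinal
$\lambda\leq\kappa$ we have
\begin{equation}\label{continuity}
\lim_{\alpha\uparrow\lambda}P_\alpha f=P_\lambda f .
\end{equation}
Indeed, given $\varepsilon>0$ there are $\beta<\lambda$ and $g\in D(Y_\beta)$ with
$\|P_\lambda f-g\|<\varepsilon$. For $\beta\leq\alpha<\lambda$ we have
$P_\alpha f=P_\alpha P_\lambda f$ and $P_\alpha g=g$, whence
$\|P_\alpha f-P_\lambda f\|\leq2\varepsilon$.

From \eqref{continuity} and transfinite induction, $f$ lies in the closed linear span
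of the $Q_\alpha f$. Moreover, for each $\varepsilon>0$ only finitely many $\alpha$
satisfy $\|Q_\alpha f\|\geq\varepsilon$. Otherwise there would be a strictly
increasing sequence of such ordinals, and \eqref{continuity} would fail at its
supremum.

For $\alpha<\kappa$, let $(\phi^\alpha_\gamma,E^\alpha_\gamma)_{\gamma\in\Gamma_\alpha}$
be the family given by the induction hypothesis for $Y_{\alpha+1}$. Define
$$
\phi_{(\alpha,\gamma)}=\tfrac12\,\phi^\alpha_\gamma\circ Q_\alpha,\qquad
E_{(\alpha,\gamma)}=E^\alpha_\gamma\qquad(\alpha<\kappa,\ \gamma\in\Gamma_\alpha).
$$
The two properties of $(Q_\alpha f)_\alpha$ just proved, together with (i) and (ii)
for each $Q_\alpha f\in D(Y_{\alpha+1})$, give (i) and (ii) for $f$.
\end{proof}

By a {\em cozero set} we mean a set $\{\varphi>0\}$, where
$\varphi:X\to[0,+\infty)$ is of class $C^k$. Translates and finite intersections of
cozero sets are cozero sets. So is $\{\nu<r\}$ for $r>0$, as one sees by composing
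$\nu$ with a smooth nonnegative function which is constant near $0$ and positive
exactly on $(-\infty,r)$. An indexed family of sets is {\em locally finite} if every
point has a neighborhood which meets the sets of only finitely many indices.

The extra derivative is spent in the following lemma, and nowhere else.

\begin{lem}\label{tests}
There are a set $I$, partitioned into subsets $I_1,I_2,\dots$, cozero sets $T_i$ and
vectors $v_i\in B_X$, $i\in I$, such that:
\begin{enumerate}
\item[(i)] each of the families $(T_i)_{i\in I_n}$ is locally finite;
\item[(ii)] for every $x\neq0$ there is $i\in I$ with $x\in T_i$ and
$\nu'(x)(v_i)\geq1/2$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $(\phi_\gamma,E_\gamma)_{\gamma\in\Gamma}$ be as in Lemma \ref{dual}. For
$s=(\gamma_1,\dots,\gamma_m)\in\Gamma^m$, $m\geq1$, the space
$E_s=E_{\gamma_1}+\dots+E_{\gamma_m}$ is separable. Hence there is a sequence
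$(v_{s,j})_j$ in $B_X$ such that $\sup_jf(v_{s,j})=\|f\|$ for all $f\in E_s$. Let $I$
consist of all triples $i=(s,j,l)$ with $j,l\in\mathbb{N}$, and put $v_i=v_{s,j}$ and
$$
T_i=\Big\{x:\ \nu(x)>\frac1l,\ \ |\phi_{\gamma_p}(\nu'(x))|>\frac1l
\ \textrm{ for } p=1,\dots,m\Big\}.
$$
Let $\theta:\mathbb{R}\to[0,+\infty)$ be smooth and positive exactly on
$(0,+\infty)$. The mapping $\nu':X\setminus\{0\}\to X^*$ is of class $C^k$, so the
function
$$
x\mapsto\theta\big(\nu(x)-l^{-1}\big)\prod_{p=1}^m
\theta\big(\phi_{\gamma_p}(\nu'(x))^2-l^{-2}\big)
$$
is of class $C^k$ on $X\setminus\{0\}$. It vanishes near the origin, and its
extension by zero shows that $T_i$ is a cozero set.

Partition $I$ into countably many classes according to the value of $(m,j,l)$, and
fix one class. The neighborhood $\{\nu<1/l\}$ of the origin meets none of its sets. A
point $x_0\neq0$ has a neighborhood on which $\|\nu'(x)-\nu'(x_0)\|<1/(2l)$. If $T_i$
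meets this neighborhood, then $\gamma_1,\dots,\gamma_m$ all belong to the finite set
$\{\gamma:|\phi_\gamma(\nu'(x_0))|\geq1/(2l)\}$. This proves (i).

Now let $x\neq0$. By Lemma \ref{dual}(ii) there are $s=(\gamma_1,\dots,\gamma_m)$ and
$f\in E_s$ such that $\phi_{\gamma_p}(\nu'(x))\neq0$ for all $p$, and
$\|f-\nu'(x)\|\leq1/8$. Then $\|f\|\geq7/8$, so $f(v_{s,j})\geq3/4$ for some $j$, and
hence $\nu'(x)(v_{s,j})\geq1/2$. For $l$ large enough we also have $x\in T_{(s,j,l)}$.
\end{proof}

We come to the central step.

\begin{lem}\label{base}
There are locally finite families $\mathcal{W}_1,\mathcal{W}_2,\dots$ of cozero sets
such that every point of $X$ belongs to members of $\bigcup_n\mathcal{W}_n$ of
arbitrarily small diameter.
\end{lem}
\begin{proof}
We use the notation of Lemma \ref{tests}. A {\em path} is a finite, possibly empty,
sequence $\sigma=((i_1,q_1),\dots,(i_m,q_m))$ with $i_p\in I$ and
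$q_p\in\mathbb{Q}\cap(0,1)$. Its {\em type} is $((n_1,q_1),\dots,(n_m,q_m))$, where
$i_p\in I_{n_p}$. There are only countably many types.

To each path we attach a point $y_\sigma$ and a cozero set $V_\sigma$. For the empty
path these are $0$ and $X$. If $\sigma'$ is obtained by appending $(i,q)$ to $\sigma$,
we put
$$
y_{\sigma'}=y_\sigma+qv_i,\qquad V_{\sigma'}=V_\sigma\cap(y_\sigma+T_i).
$$

The sets $V_\sigma$ of any fixed type form a locally finite family. We check this by
induction on the length. Suppose that a neighborhood of $x_0$ meets $V_\sigma$ for only
finitely many paths $\sigma$ of a given type, and fix $(n,q)$. For each of these paths
the family $(y_\sigma+T_i)_{i\in I_n}$ is locally finite. Hence a smaller neighborhood
of $x_0$ meets $V_{\sigma'}$ for only finitely many paths $\sigma'$ of the type
obtained by appending $(n,q)$.

Fix $x\in X$, and let
$$
A=\{y_\sigma:\ x\in V_\sigma\}.
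$$
Then $0\in A$. Suppose that $x\in V_\sigma$ and $y_\sigma\neq x$. By Lemma
\ref{tests}(ii) there is $i\in I$ with $x-y_\sigma\in T_i$ and
$\nu'(x-y_\sigma)(v_i)\geq1/2$. For any $q\in\mathbb{Q}\cap(0,1)$, the path $\sigma'$
obtained by appending $(i,q)$ to $\sigma$ satisfies $x\in V_{\sigma'}$, so
$y_\sigma+qv_i\in A$. Lemma \ref{descent} now shows that $x\in\overline A$.

For a path $\sigma$ and $l\in\mathbb{N}$, consider the cozero set
$$
W_{\sigma,l}=V_\sigma\cap\{x:\nu(x-y_\sigma)<1/l\}.
$$
Its diameter is at most $2/l$. When $l$ and the type of $\sigma$ are fixed, these sets
form a locally finite family, and there are countably many such families. By the
previous paragraph and the inequality $\nu\leq L\|\cdot\|$, for every $l$ each point of
$X$ lies in some $W_{\sigma,l}$.
\end{proof}

It remains to glue. The passage from a base as in Lemma \ref{base} to partitions of
unity is standard (compare \cite{Tor} and \cite[Section VIII.3]{DGZ}), and we carry it
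out directly on $M$.

Let $\mathcal U$ be an open covering of $M$. Since $M$ is paracompact, it has a locally
finite open covering $(O_a)$ such that each $\overline{O_a}$ is contained in a member
of $\mathcal U$ and in the domain $U_a$ of a chart $h_a$. For each $W\in\mathcal W_n$
choose a $C^k$ function $\varphi_W\geq0$ on $X$ with $W=\{\varphi_W>0\}$.

Suppose that $\overline W\subset h_a(O_a)$. The set $h_a^{-1}(\overline W)$ is closed
in $U_a$ and contained in $\overline{O_a}\subset U_a$, so it is closed in $M$. Therefore
$\varphi_W\circ h_a$, extended by zero, is a $C^k$ function on $M$ with support in
$O_a$. Let $\mathcal F_n$ be the family of all functions obtained in this way, as $a$
varies and $W$ runs over $\mathcal W_n$.

The supports of the members of $\mathcal F_n$ form a locally finite family. Indeed, a
point $p$ has a neighborhood meeting only those finitely many $\overline{O_a}$ which
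contain $p$, and for each of these $\mathcal W_n$ is locally finite at $h_a(p)$. Also,
by Lemma \ref{base}, at each point of $M$ some member of some $\mathcal F_n$ is
positive.

Thus $s_n=\sum_{\varphi\in\mathcal F_n}\varphi$ is of class $C^k$. Take a smooth
function $\eta:\mathbb{R}\to[0,1]$ with $\eta(0)=0$ and $\eta=1$ on $[1,+\infty)$. In
analogy with \eqref{ordered}, put
$$
\psi_{n,\varphi}=\varphi\prod_{j<n}\big(1-\eta(ns_j)\big)
\qquad(n\in\mathbb{N},\ \varphi\in\mathcal F_n).
$$
Given $p\in M$, let $m$ be the first index with $s_m(p)>0$. Then
$\psi_{m,\varphi}(p)=\varphi(p)>0$ for some $\varphi\in\mathcal F_m$. On a neighborhood
of $p$ we have $s_m>c$ for some $c>0$, and there $\psi_{n,\varphi}$ vanishes whenever
$n>\max\{m,1/c\}$. So the supports of all the $\psi_{n,\varphi}$ form a locally finite
family refining $\mathcal U$, and the sum of these functions is positive and of class
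$C^k$. Dividing by this sum we obtain the desired partition of unity. \qed

\section{Proof of Theorem \ref{LUR}}

Here Lemma \ref{descent} will be applied to the norm itself. The directions of descent
are selected by a first-index rule, as in Stone's proof that metric spaces are
paracompact \cite{Sto}. Partitions of unity are replaced by suprema of convex functions
with small weights, which is the mechanism of Deville's lemma
\cite[Lemma VII.1.1]{DGZ}. The use of Stone's decompositions together with this lemma is
developed in \cite{OT}, and the lemma is applied recursively in \cite{HJNR, Hay08}. The
new point is to run the recursion over translates of the given point.

Let $J(z)\in X^*$ be the derivative of the norm at $z\neq0$, so that $\|J(z)\|=1$ and
$J(z)(z)=\|z\|$. We need the following classical fact \cite[Section I.1]{DGZ}.

\begin{thm}[\v{S}mulyan]\label{Smulyan}
Suppose that the norm of $X$ is Fr\'echet differentiable away from the origin. For every
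$z\neq0$ and $\varepsilon>0$ there is $\delta>0$ such that $\|f-J(z)\|<\varepsilon$
whenever $f\in B_{X^*}$ and $f(z)>\|z\|-\delta$. In particular, $J$ is norm-to-norm
continuous.
\end{thm}

Write $B_X=\{v_i:i\in I\}$, where $I$ is now a well-ordered set. For $i\in I$ and
$n\in\mathbb{N}$ define
$$
D_{i,n}=\Big\{f\in B_{X^*}:\ f(v_i)\geq\frac12+\frac1n,\ \ f(v_j)\leq\frac12
\ \textrm{ for all } j<i\Big\},
$$
$$
p_{i,n}(x)=\sup\big\{f(x):f\in D_{i,n}\cup\{0\}\big\}.
$$
Each $p_{i,n}$ is convex, and $0\leq p_{i,n}\leq\|\cdot\|$. The next lemma is a form of
the $\sigma$-slicely continuous character of the duality mapping, which is studied in
\cite{MOTV}.

\begin{lem}\label{gap}
For every $z\neq0$ there are $i\in I$, $n\in\mathbb{N}$ and $\delta>0$ such that
$$
J(z)(v_i)>\tfrac12,\qquad p_{i,n}(z)=\|z\|,\qquad
p_{j,n}(z)\leq\|z\|-\delta\ \textrm{ for all } j\neq i.
$$
\end{lem}
\begin{proof}
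Let $i$ be the first index with $J(z)(v_i)>1/2$. Then $J(z)\in D_{i,n}$ for some $n$, and
so $p_{i,n}(z)=\|z\|$. If $j\neq i$ and $f\in D_{j,n}$, then evaluation at
$v_{\min\{i,j\}}$ shows that $\|f-J(z)\|\geq1/n$. It suffices to take the number $\delta$
given by Theorem \ref{Smulyan} for $\varepsilon=1/n$, decreased if necessary so that
$\delta\leq\|z\|$.
\end{proof}

Let $\mathcal K$ be the set of convex functions $u:X\to[0,+\infty)$ for which there is a
constant $C$ with $u(x)\leq C(1+\|x\|^2)$ for all $x$. For $u\in\mathcal K$,
$n,m\in\mathbb{N}$ and $q\in\mathbb{Q}\cap(0,1)$, put
$$
(S_{n,m,q}u)(x)=\sup_{j\in I}\Big\{p_{j,n}(x)+\frac1m\,u(x-qv_j)\Big\}.
$$
Since $\|v_j\|\leq1$, this function again belongs to $\mathcal K$. Let $\mathcal C$ be the
smallest subset of $\mathcal K$ which contains $\|\cdot\|^2$ and is stable under all the
operations $S_{n,m,q}$. The set $\mathcal C$ is countable. For a convex function $u$ we
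write
$$
\Delta_u(x,x')=u(x)+u(x')-2u\Big(\frac{x+x'}2\Big)\geq0 .
$$

\begin{lem}\label{transfer}
Let $z\neq0$, and let $(z_l)$ be a sequence in $X$ such that $\Delta_u(z,z_l)\to0$ for all
$u\in\mathcal C$. Then there is $v\in B_X$ such that $J(z)(v)>1/2$ and
$$
\Delta_u(z-qv,\,z_l-qv)\to0\qquad\textrm{for all } u\in\mathcal C
\textrm{ and } q\in\mathbb{Q}\cap(0,1).
$$
\end{lem}
\begin{proof}
Take $i,n,\delta$ from Lemma \ref{gap}, and let $v=v_i$. Fix $u$ and $q$. Since $u$ is
bounded on bounded sets, we can choose $m$ so large that $u(z-qv_j)/m\leq\delta/2$ for all
$j\in I$. Put
$$
w_j(x)=p_{j,n}(x)+\frac1m\,u(x-qv_j),\qquad w=\sup_j w_j=S_{n,m,q}u\in\mathcal C .
$$
By Lemma \ref{gap} we have $w(z)\geq\|z\|$, and therefore
\begin{equation}\label{isolated}
w_j(z)\leq\|z\|-\delta/2\leq w(z)-\delta/2\qquad\textrm{for all } j\neq i.
\end{equation}
For each $l$ choose $j_l\in I$ such that
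$$
w_{j_l}\Big(\frac{z+z_l}2\Big)\geq w\Big(\frac{z+z_l}2\Big)-\frac1l .
$$
As $w(z_l)\geq w_{j_l}(z_l)$, we get
$$
\Delta_w(z,z_l)+\frac2l\ \geq\ \big(w(z)-w_{j_l}(z)\big)+\Delta_{w_{j_l}}(z,z_l).
$$
The left side tends to zero, and both terms on the right are nonnegative, so both tend to
zero. By \eqref{isolated}, the first one forces $j_l=i$ for all large $l$. Since $p_{i,n}$
is convex, the second one then gives
$$
0\leq\frac1m\,\Delta_u(z-qv,z_l-qv)\leq\Delta_{w_i}(z,z_l)\to0 . \qedhere
$$
\end{proof}

We can now define the norm. Enumerate $\mathcal C$ as $(u_j)_{j\in\mathbb{N}}$, and choose
numbers $c_j>0$ such that $c_ju_j(x)\leq2^{-j}(1+\|x\|^2)$ for all $x$. The function
$$
\Phi(x)=\|x\|^2+\sum_{j=1}^\infty c_j\big(u_j(x)+u_j(-x)\big)
$$
is even, convex and bounded on bounded sets, hence Lipschitz on bounded sets. With
$c=\Phi(0)+1$, the set $\{\Phi\leq c\}$ is a closed, bounded, convex and symmetric
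neighborhood of the origin. It is thus the unit ball of an equivalent norm $|\cdot|$, and
$\Phi=c$ on the unit sphere of this norm.

Suppose that $|x|=|x_l|=1$ and $|x+x_l|\to2$. The distance from $(x+x_l)/2$ to the unit
sphere tends to zero, so $\Phi((x+x_l)/2)\to c$, and $\Delta_\Phi(x,x_l)\to0$. All the
summands of $\Phi$ are convex, and hence $\Delta_u(x,x_l)\to0$ for every $u\in\mathcal C$.
In other words, the origin belongs to the set
$$
A=\big\{y\in X:\ \Delta_u(x-y,\,x_l-y)\to0\ \textrm{ for all } u\in\mathcal C\big\}.
$$
If $y\in A$ and $y\neq x$, apply Lemma \ref{transfer} to $z=x-y$ and $z_l=x_l-y$. It gives
$v\in B_X$ such that $J(x-y)(v)>1/2$, and $y+qv\in A$ for all $q\in\mathbb{Q}\cap(0,1)$.
By Lemma \ref{descent}, with $\nu=\|\cdot\|$, we conclude that $x\in\overline A$.

Finally, the function $u=\|\cdot\|^2$ belongs to $\mathcal C$, and the triangle inequality
gives
$$
\Delta_u(a,b)=\|a\|^2+\|b\|^2-\tfrac12\|a+b\|^2\geq\tfrac12\big(\|a\|-\|b\|\big)^2 .
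$$
So $\|x_l-y\|\to\|x-y\|$ for every $y\in A$, and consequently
$$
\limsup_{l\to\infty}\|x_l-x\|\leq2\inf_{y\in A}\|x-y\|=0 .
$$
The norm $|\cdot|$ is therefore locally uniformly rotund, and Theorem \ref{LUR} is proved.
\qed

\begin{thebibliography}{99}

\bibitem{AFLR}
D. Azagra, J. Ferrera, F. L\'opez-Mesas, and Y. Rangel, {\em Smooth approximation of
Lipschitz functions on Riemannian manifolds}, J. Math. Anal. Appl. 326 (2007), 1370--1378.

\bibitem{BF}
R. Bonic and J. Frampton, {\em Smooth functions on Banach manifolds}, J. Math. Mech. 15
(1966), 877--898.

\bibitem{DGZ}
R. Deville, G. Godefroy, and V. Zizler, {\em Smoothness and renormings in Banach spaces},
Pitman Monographs and Surveys in Pure and Applied Mathematics 64, Longman, 1993.

\bibitem{Eke}
I. Ekeland, {\em On the variational principle}, J. Math. Anal. Appl. 47 (1974), 324--353.

\bibitem{FG}
M. Fabian and G. Godefroy, {\em The dual of every Asplund space admits a projectional
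resolution of the identity}, Studia Math. 91 (1988), 141--151.

\bibitem{FM}
R. Fry and S. McManus, {\em Smooth bump functions and the geometry of Banach spaces: a brief
survey}, Expo. Math. 20 (2002), 143--183.

\bibitem{GTWZ}
G. Godefroy, S. Troyanski, J. Whitfield, and V. Zizler, {\em Smoothness in weakly compactly
generated Banach spaces}, J. Funct. Anal. 52 (1983), 344--352.

\bibitem{HH}
P. H\'ajek and R. Haydon, {\em Smooth norms and approximation in Banach spaces of the type
$C(K)$}, Q. J. Math. 58 (2007), 221--228.

\bibitem{HJ}
P. H\'ajek and M. Johanis, {\em Smooth analysis in Banach spaces}, De Gruyter, 2014.

\bibitem{Hay96}
R. Haydon, {\em Smooth functions and partitions of unity on certain Banach spaces}, Quart. J.
Math. Oxford 47 (1996), 455--468.

\bibitem{Hay99}
R. Haydon, {\em Trees in renorming theory}, Proc. London Math. Soc. 78 (1999), 541--584.

\bibitem{Hay08}
R. Haydon, {\em Locally uniformly convex norms in Banach spaces and their duals}, J. Funct.
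Anal. 254 (2008), 2023--2039.

\bibitem{HJNR}
R. Haydon, J. E. Jayne, I. Namioka, and C. A. Rogers, {\em Continuous functions on totally
ordered spaces that are compact in their order topologies}, J. Funct. Anal. 178 (2000), 23--63.

\bibitem{Joh}
M. Johanis, {\em Smooth partitions of unity on Banach spaces}, J. Funct. Anal. 273 (2017),
295--303.

\bibitem{Led}
M. Leduc, {\em Densit\'e de certaines familles d'hyperplans tangents}, C. R. Acad. Sci. Paris
S\'er. A 270 (1970), 326--328.

\bibitem{McL}
D. McLaughlin, {\em Smooth partitions of unity in preduals of WCG spaces}, Math. Z. 211 (1992),
189--194.

\bibitem{MOTV}
A. Molt\'o, J. Orihuela, S. Troyanski, and M. Valdivia, {\em A nonlinear transfer technique for
renorming}, Lecture Notes in Mathematics 1951, Springer, 2009.

\bibitem{OT}
J. Orihuela and S. Troyanski, {\em Deville's master lemma and Stone's discreteness in renorming
theory}, J. Convex Anal. 16 (2009), 959--972.

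\bibitem{Sto}
A. H. Stone, {\em Paracompactness and product spaces}, Bull. Amer. Math. Soc. 54 (1948),
977--982.

\bibitem{Tac}
D. G. Tacon, {\em The conjugate of a smooth Banach space}, Bull. Austral. Math. Soc. 2 (1970),
415--425.

\bibitem{Tor}
H. Toru\'nczyk, {\em Smooth partitions of unity on some non-separable Banach spaces}, Studia
Math. 46 (1973), 43--51.

\bibitem{Van}
J. Vanderwerff, {\em Smooth approximations in Banach spaces}, Proc. Amer. Math. Soc. 115 (1992),
113--120.

\end{thebibliography}
\end{document}
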